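\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\two}{\mathsf{2}}
\newcommand{\Mob}{\mathrm{Mob}}

\title{The stable existence of conformally flat structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C18; Secondary 57M50, 57R42, 22E40}

\begin{document}

\begin{abstract}
In each dimension $n\geq 3$ we construct one closed manifold $N$ such that every closed manifold which is formally conformally flat, for instance every stably parallelizable one, becomes conformally flat after connected sum with enough copies of $N$. This is an analogue of Taubes' theorem on anti-self-dual metrics. It strengthens results of Kapovich in dimensions three and four and extends them to all dimensions. The method is to double, as in Sussman's higher-dimensional Pochhammer contours, and then to replace the singularities by a fixed model.
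\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For each $n\geq 3$, let $\Mob_n=\mathrm{O}^+(n+1,1)$ be the group of M\"obius transformations of $\Sp^n$. A \emph{M\"obius structure} on a smooth $n$-manifold is an atlas with values in $\Sp^n$ and transition maps locally in $\Mob_n$. By Liouville's theorem, this is the same as a conformal class of (locally) conformally flat metrics. Many closed manifolds have no such structure. The only simply connected one that does is the sphere \cite{Kuiper}, and $3$-manifolds modeled on Nil or Sol have none \cite{Goldman}. On the other hand, connected sums of conformally flat manifolds are conformally flat \cite{Kulkarni}. One therefore asks which obstructions survive when summands may be added.

The model for such a question is Taubes' theorem \cite{Taubes}: every closed oriented $4$-manifold has an anti-self-dual metric after connected sum with enough copies of $\overline{\mathbb{CP}}{}^2$. Motivated by it, Kapovich \cite{Kapovich} proved that for every closed spin $4$-manifold $M$ there is a closed $M'$ such that $M\# M'$ is conformally flat. The three-dimensional counterpart is also his, and is recalled in \cite{Kapovich}. The proof removes a union of round balls meeting at Coxeter angles and reflects in their boundaries. This is a low-dimensional device, and the manifold $M'$ it produces depends on $M$. As far as we know, three problems have remained open:
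\begin{itemize}
\item Is there such a theorem for $n\geq 5$?
\item Exactly which manifolds are summands of closed conformally flat manifolds?
\item In any dimension $n\geq3$, can one always add copies of a single manifold, as Taubes does?
\end{itemize}
We settle all three. Strict hyperbolization \cite{CD}, including its recent tangential refinement \cite{BRR}, does not address them. It replaces $M$ by an aspherical manifold mapping to $M$, and so does not retain $M$ as a summand.

The double used in part (b) of the theorem below comes from Sussman's regularization of Dotsenko--Fateev integrals \cite{Sussman}. There, a manifold-with-corners (mwc) $C$ is closed up by passing to its double $\two(C)$, a close relative of Davis' reflection construction \cite{Davis}. The projection $\Pi:\two(C)\to C$ folds along the facets. Each fold $r\mapsto |r|$ is then replaced by a rescaled copy of one fixed detour, Pochhammer's loop. Our treatment of singularities resembles this last step. If $C$ is conformally flat, then its charts composed with $\Pi$ are singular along the folds, but $\two(C)$ carries a \emph{formal} M\"obius structure. We break the singularities into very small pieces and replace each by a rescaled copy of a fixed detour. Here the detour is the complement of a ball in a closed manifold $N$. Most of the work lies in constructing $N$ and in showing that one $N$ suffices.

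For a homomorphism $\rho:\pi_1(M)\to\Mob_n$, let
\[
\xi_\rho=\widetilde M\times_\rho\R^{n+1,1}
\]
be the associated flat vector bundle. Call $M$ \emph{formally conformally flat} if $TM$ is stably isomorphic to $\xi_\rho$ for some $\rho$. Conformally flat manifolds have this property (Lemma~\ref{lem:formal}), and so do stably parallelizable manifolds. Our main result is:

\begin{theorem}
For each $n\geq 3$ there is a closed, connected, orientable, conformally flat $n$-manifold $N$, admitting an orientation-reversing diffeomorphism, with the following properties.
\begin{enumerate}
\item[(a)] If $M$ is a closed, connected, formally conformally flat $n$-manifold, then $M\#kN$ is conformally flat for all sufficiently large $k$.
\item[(b)] Let $C$ be a compact connected $n$-dimensional mwc with nonempty boundary, contained in a conformally flat Riemannian $n$-manifold, and let $B\subset C^\circ$ be compact. For all sufficiently large $k$, the manifold $\two(C)\#kN$ has a conformally flat metric in which a neighborhood of $B$ embeds isometrically.
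\end{enumerate}
\end{theorem}

No condition is placed on the holonomy in (b). Thus every compact part of a conformally flat manifold is part of a closed one.

\begin{corollary}
Let $M$ be a closed connected smooth $n$-manifold, $n\geq 3$.
\begin{enumerate}
\item $M$ is a connected summand of a closed conformally flat manifold if and only if $M\setminus\{\mathrm{pt}\}$ is conformally flat. This holds whenever $M\setminus\{\mathrm{pt}\}$ is parallelizable, and for simply connected $M$ only then.
\item If $M$ is simply connected, then $M\#kN$ is conformally flat for some $k$ if and only if $M$ is stably parallelizable.
\item The hypothesis in \textup{(a)} is also necessary when $n\equiv 3,5,6,7\pmod 8$, and when $4\mid n$ and $M$ is orientable.
\item If $n=3$, then $M\#kN$ is conformally flat for all large $k$, whatever $M$ is.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not identify the diffeomorphism type of $N$ or estimate $k$. Nor do we claim the converse of (a) outside the cases listed.
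\end{remark}

\section{Doubles and formal M\"obius structures}

Fix a connected $n$-manifold $M$ and a homomorphism $\rho:\pi_1(M)\to\Mob_n$. The bundle $E_\rho=\widetilde M\times_\rho\Sp^n$ has a horizontal foliation of codimension $n$, whose normal bundle is the vertical tangent bundle $\mathcal V$. A map from an $n$-manifold to $E_\rho$ which is transverse to this foliation pulls back a M\"obius structure. Conversely, the developing map of a M\"obius structure on $M$ with holonomy $\rho$ is a transverse section of $E_\rho$.

A \emph{formal M\"obius structure} is a section $f$ of some $E_\rho$ together with an isomorphism $\Phi:TM\to f^*\mathcal V$. It is \emph{integrable} on an open set if $\Phi$ is the vertical part of $df$ there. A \emph{domain} will mean a compact codimension-zero submanifold with smooth boundary, possibly empty.

\begin{lemma}\label{lem:formal}
A formal M\"obius structure determines a stable isomorphism between $TM$ and $\xi_\rho$. Conversely, if $M$ is closed and such a stable isomorphism is given, then $M$ has a formal M\"obius structure. If the stable isomorphism comes from a formal structure near a domain $B$, then that structure can be kept near $B$.
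\end{lemma}
\begin{proof}
Split $\xi_\rho=\xi_+\oplus\xi_-$ into positive and negative definite subbundles. The line bundle $\xi_-$ is trivial, because $\Mob_n$ preserves time orientation. We may identify $E_\rho$ with the sphere bundle of $\xi_+$, and then $\xi_+=f^*\mathcal V\oplus\R f$ for any section $f$. So $(f,\Phi)$ gives an isomorphism $TM\oplus\R\to\xi_+$ sending $(0,1)$ to $f$. In the other direction, an isomorphism $TM\oplus\R\to\xi_+$ gives $f$, by normalizing the image of $(0,1)$, and gives $\Phi$, by passing to quotients.

Finally, $\mathrm O/\mathrm O(n+1)$ is $n$-connected. Hence a stable isomorphism between bundles of rank $n+1$ over $M$ is homotopic to an actual one, relative to any domain over which it already is one.
\end{proof}

Now let $C$ and $B$ be as in part (b) of the theorem. We enlarge $B$ to a domain in $C^\circ$. Let $\varrho_1,\dots,\varrho_d$ be boundary-defining functions for the facets of $C$, all equal to $1$ near $B$. We realize the double as
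\begin{equation}\label{eq:double}
\two(C)=\{(p,t)\in C\times\R^d:\ t_i^2=\varrho_i(p)\text{ for all }i\},\qquad \Pi(p,t)=p.
\end{equation}
It consists of $2^d$ sheets, one for each choice of signs of the $t_i$, glued along facets as in \cite[\S2]{Sussman}. Near a point of $\partial C$, the $\varrho_i$ which vanish there are part of a coordinate system. Replacing them by the $t_i$ gives coordinates on $\two(C)$. Thus $\two(C)$ is a closed connected smooth manifold. We regard $B$ as lying in the sheet where all $t_i\geq0$.

\begin{proposition}\label{prop:double}
The manifold $\two(C)$ has a formal M\"obius structure which, near $B$, is integrable and induces the given structure.
\end{proposition}
\begin{proof}
The forms $2t_i\,dt_i-d\varrho_i$ are independent along $\two(C)$. They give an exact sequence
\[
0\to T\two(C)\to\Pi^*TC\oplus\R^d\to\R^d\to0 .
\]
Splitting it yields $T\two(C)\oplus\R^d\cong\Pi^*TC\oplus\R^d$. Near $B$ we have $t_i=1$ and $d\varrho_i=0$, so there we may take this isomorphism to be $d\Pi\oplus\mathrm{id}$. The M\"obius structure on $C$ gives a stable isomorphism between $TC$ and a bundle $\xi_\rho$. Pull it back by $\Pi$, compose, and apply Lemma~\ref{lem:formal}.
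\end{proof}

\section{Closing up an immersed manifold}

An immersion of an $n$-manifold in $\Sp^n$ pulls back a M\"obius structure. This section is devoted to the following statement.

\begin{proposition}\label{prop:close}
Let $j:A\to\Sp^n$ be an immersion of an $n$-manifold, and let $K\subset A$ be compact. Then some neighborhood of $K$ embeds, as a M\"obius manifold, in a closed orientable M\"obius manifold $Q$, possibly disconnected.
\end{proposition}

The idea is to cover $K$ by small round balls and to look at the polyhedral dome which they span in $\Hy^{n+1}$. Its faces lie on hyperplanes, and we wrap these up into closed hypersurfaces of an arithmetic manifold. The dome then becomes part of a closed, locally convex hypersurface. No condition on the angles between the balls is needed. The correspondence between M\"obius structures and domes is due to Thurston and to Kulkarni--Pinkall \cite{KP}. The use of congruence subgroups to control hypersurfaces goes back to Millson \cite{Millson}.

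We use the ball model of $\Hy^{n+1}$, with boundary $\Sp^n$, and one standard fact about a nonempty closed convex set $W\subset\Hy^{n+1}$; see \cite{EpM}. Each $z\in\Sp^n\setminus\partial_\infty W$ has a unique \emph{nearest point} in $W$, at which the Busemann function of $z$ is minimal. The \emph{Gauss map}, which sends an outward unit normal of $W$ to the endpoint of its geodesic ray, is a homeomorphism onto $\Sp^n\setminus\partial_\infty W$. Its inverse sends $z$ to the unit vector at the nearest point which points to $z$.

After replacing $K$ by a compact neighborhood, it is enough to find an injection $K\to Q$ which is a local M\"obius isomorphism on the interior. Give $A$ the pulled-back round metric. Choose $r\in(0,10^{-3})$ such that, for every $p\in K$, the map $j$ takes the metric ball $D(p,100r)$ diffeomorphically onto the round ball of the same radius.

Present $\Hy^{n+1}$ by means of the form
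\[
q=x_0^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2,\qquad L=\Z[\sqrt2]^{n+2}.
\]
The Galois conjugate of $q$ is positive definite, and the directions of vectors in $L$ are dense. We can therefore cover $K$ by a finite family $\mathcal B$ of open round balls in $A$ with the following properties. Each $b\in\mathcal B$ has radius less than $r$ and meets $K$, and the sphere $\partial j(b)$ bounds a hyperplane $P_b=v_b^\perp$ with $v_b\in L$. Let $H_b$ be the open half-space bounded by $P_b$ and $j(b)$.

Call two balls of $\mathcal B$ \emph{adjacent} if their closures meet in $A$. The choice of $r$ gives:
\begin{equation}\label{eq:adjacent}
\text{if $b,b''$ are adjacent to $b'$ and $\overline{j(b)}\cap\overline{j(b'')}\neq\varnothing$, then $b,b''$ are adjacent.}
\end{equation}

For $p\in K$, let $W_p$ be the complement in $\Hy^{n+1}$ of the half-spaces $H_b$ with $b\subset D(p,50r)$. It is a convex polyhedron, and $j(p)\notin\partial_\infty W_p$. Let $x(p)\in W_p$ be the nearest point to $j(p)$.

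\begin{lemma}\label{lem:dome}
The point $x(p)$ is within Euclidean distance $r$ of $j(p)$. If $p'\in K$ is within distance $r$ of $p$, then $W_p$ and $W_{p'}$ agree near $x(p')$, and $x(p')$ is the nearest point of $W_p$ to $j(p')$. In particular, $X=x(K)$ is compact.
\end{lemma}
\begin{proof}
The set $W_p$ contains the Euclidean ball of radius $1-r$ about the origin. The open horoball based at $j(p)$ whose boundary passes through $x(p)$ misses $W_p$, so its Euclidean diameter is at most $r$. This is the first claim.

A ball used for just one of $W_p,W_{p'}$ lies in $D(p,51r)$ and is at distance at least $40r$ from $p$. Its half-space is therefore at Euclidean distance more than $10r$ from $j(p)$. So $W_p$ and $W_{p'}$ agree near $x(p')$. A local minimum of a Busemann function on a convex set is global, which gives the second claim. It follows that $x$ is continuous.
\end{proof}

Choose $\delta>0$ such that any two of the $P_b$ are at distance either $0$ or more than $2\delta$. For an odd prime $\ell$, let $\Gamma$ be the group of time-preserving isometries of $(L,q)$ congruent to $1$ modulo $\ell$. It is torsion-free, preserves orientation, and is cocompact \cite{Borel}.

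\begin{lemma}\label{lem:congruence}
If $\ell$ is large, then the following hold for all $\gamma\in\Gamma$ and $b,b'\in\mathcal B$.
\begin{enumerate}
\item If $d(\gamma P_b,P_{b'})\leq2\delta$, then $\overline{j(b)}$ meets $\overline{j(b')}$.
\item If $\gamma P_b$ meets $X$, then $\gamma P_b=P_b$.
\item If $\gamma X$ meets $X$, then $\gamma=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A subset of $\Z[\sqrt2]$ which is bounded at both real places is finite. At the conjugate place, $\gamma$ lies in a compact group. At the identity place, the three hypotheses bound $q(\gamma v_b,v_{b'})$, $\gamma v_b$, and $\gamma$ respectively, independently of $\ell$. These quantities thus range over finite sets independent of $\ell$. They are congruent modulo $\ell$ to $q(v_b,v_{b'})$, $v_b$, and $1$, so for large $\ell$ they are equal to them.

This proves (2) and (3). In (1) it gives $d(P_b,P_{b'})=d(\gamma P_b,P_{b'})\leq2\delta$. This distance is then zero, so the boundary spheres meet.
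\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
Fix a large $\ell$. The boundedness argument just used shows that the translates $\gamma P_b$ are locally finite. Hence the image $Y_b$ of $P_b$ in $\Hy^{n+1}/\Gamma$ is compact and is locally a finite union of hyperplanes. Let $T_b$ be its open $\delta$-neighborhood. We glue these neighborhoods according to the pattern of the balls \emph{in $A$}:
\[
\mathcal T=\Big(\bigsqcup_{b\in\mathcal B}T_b\times\{b\}\Big)\Big/\!\sim,\qquad
(y,b)\sim(y',b')\iff y=y'\text{ and $b,b'$ are adjacent}.
\]
The relation is transitive by Lemma~\ref{lem:congruence}(1) and \eqref{eq:adjacent}. The projection $\mathcal T\to\Hy^{n+1}/\Gamma$ is a local homeomorphism. Two distinct points with the same projection lie in $T_b\times\{b\}$ and $T_{b'}\times\{b'\}$ for nonadjacent $b,b'$, and these open sets have disjoint images. So $\mathcal T$ is Hausdorff. It is an oriented, incomplete hyperbolic manifold. The copies of the $Y_b$ form a compact subset $\mathcal Y\subset\mathcal T$, which near each point is a finite hyperplane arrangement.

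Cut $\mathcal T$ along $\mathcal Y$. A point of the resulting space $\mathcal T'$ is a point of $\mathcal T$ together with a chamber of the local arrangement there. (At a normal crossing of $m$ hyperplanes this gives $2^m$ sheets, as in \eqref{eq:double}.) The boundary of $\mathcal T'$ is compact, and $\mathcal T'$ is locally isometric to convex polyhedra in $\Hy^{n+1}$.

Let $Q$ be the space of outward unit normal vectors of $\mathcal T'$. It is a closed subset of the unit tangent bundle over $\partial\mathcal T'$, hence compact and Hausdorff. The Gauss maps of the local polyhedral models are homeomorphisms from open subsets of $Q$ onto open subsets of $\Sp^n$. If the models are chosen compatibly with the orientation of $\mathcal T$, then these charts differ by orientation-preserving elements of $\Mob_n$. So $Q$ is a closed oriented M\"obius manifold.

It remains to embed $K$. Given $p\in K$, choose $b\sub D(p,50r)$ with $x(p)\in P_b$. Any two such balls are adjacent, since their boundary spheres meet in $\Sp^n$ and $j$ is injective on $D(p,100r)$. So $x(p)$ defines a point $\bar x(p)\in\mathcal T$, represented in $T_b\times\{b\}$, independently of the choice.

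By Lemma~\ref{lem:dome}, $b$ and all balls adjacent to it lie in $D(p,20r)$. By Lemma~\ref{lem:congruence}(2), the local arrangement at $\bar x(p)$ is the projection of the hyperplanes $P_{b'}$ through $x(p)$ with $b'$ adjacent to $b$. These are exactly the hyperplanes through $x(p)$ used to define $W_p$. Since $W_p$ has nonempty interior, it determines a chamber at $\bar x(p)$. The unit vector at $x(p)$ pointing to $j(p)$ is an outward normal of this chamber. Call the resulting point $\iota(p)\in Q$.

By Lemma~\ref{lem:dome}, near $p$ the map $\iota$ is $j$ followed by the inverse of the Gauss chart of $W_p$. It is therefore a local M\"obius isomorphism on the interior of $K$. Suppose that $\iota(p)=\iota(p')$. Then $x(p)=x(p')$ by Lemma~\ref{lem:congruence}(3). The normals agree, so $j(p)=j(p')$. The balls chosen for $p$ and $p'$ are adjacent, so $p'\in D(p,100r)$. Hence $p=p'$.
\end{proof}

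\section{Main construction}

We now define the local singularities and the manifold $N$ that replaces them. Everything in this section depends only on $n$.

Let $c=30^{n-1}$. Choose smooth functions $\varphi:[0,\infty)\to[0,1]$ and $\theta:\R\to[0,1]$ such that
\[
\varphi=1\text{ on }[0,1],\quad \varphi=0\text{ on }[2,\infty),\qquad
\theta=0\text{ on }(-\infty,\tfrac13],\quad \theta=1\text{ on }[\tfrac23,\infty).
\]
Write points of $\R^n$ as $(y,t)\in\R^{n-1}\times\R$. Let $\mathcal A$ be the set of smooth functions $a$ on $\{|y|\leq3\}$ with
\begin{equation}\label{eq:bound}
\|a\|_{C^2}\leq c+c(c+1)\big(1+\|\varphi(|\cdot|)\|_{C^2}\big).
\end{equation}
For $a\in\mathcal A$, define $G_a$ on $U=\{|y|<3\}\times(0,1)$ by
\begin{equation}\label{eq:model}
G_a(y,t)=\big(y,\ t+a(y)-(c+1)\theta(t)\varphi(|y|)\big).
\end{equation}
Outside the box $R=\{|y|\leq2\}\times[\frac13,\frac23]$, its Jacobian determinant is $1$. Inside the box, $G_a$ folds and runs backwards in $t$, in the manner of the wrinkles of \cite{Wrinkle}. Fix smooth convex bodies $D,D'$ with $R\subset D^\circ$, $D\subset (D')^\circ$, and $D'\subset U$.

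\begin{proposition}\label{prop:N}
There exist $\eta>0$ and a closed connected orientable M\"obius manifold $N$, admitting an orientation-reversing diffeomorphism, with the following property. Suppose that $G:U\to\R^n$ is smooth and $\|G-G_a\|_{C^1(D')}<\eta$ for some $a\in\mathcal A$. Then $D'\#N$ has a M\"obius structure which is pulled back by $G$ near $\partial D'$.
\end{proposition}

The point is that the \emph{outside} of the singularity is an immersed ball. We close up that ball and use its complement as the new inside.

\begin{proof}
Let $S=D'\setminus D^\circ$. Choose a smooth $\chi:S\to[0,1]$ equal to $0$ near $\partial D$ and $1$ near $\partial D'$. On $S$, the differentials $dG_a$ and their inverses are bounded uniformly for $a\in\mathcal A$. So there is $\eta>0$ such that $\chi G+(1-\chi)G_a$ is an immersion of $S$ whenever $a\in\mathcal A$ and $\|G-G_a\|_{C^1(S)}<2\eta$. By Arzel\`a--Ascoli, there are $a_1,\dots,a_m\in\mathcal A$ such that every $a\in\mathcal A$ is within $\eta$ of one of them in $C^1$.

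Extend each $a_i$ to a smooth compactly supported function on $\R^{n-1}$. Let $\lambda:\R\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $[0,1]$, with $|\lambda'|$ very small. Then
\[
(y,t)\mapsto\Big(y,\ t+\lambda(t)\big(a_i(y)-(c+1)\theta(t)\varphi(|y|)\big)\Big)
\]
extends $G_{a_i}$ and is the identity outside a compact set. Its last component has positive $t$-derivative off $R$. It therefore defines an immersion
\[
j_i:\Sp^n\setminus R\to\Sp^n,\qquad \Sp^n=\R^n\cup\{\infty\}.
\]
Let $K_i$ be the closed ball $\Sp^n\setminus D^\circ$, with the M\"obius structure pulled back by $j_i$.

Apply Proposition~\ref{prop:close} to the disjoint union of the $K_i$. Let $N'$ be the connected sum of the components of the resulting manifold, and set $N=N'\#\overline{N'}$. We perform these sums by inversion in small round spheres away from the $K_i$, as in \cite{Kulkarni}. Then $N$ is a closed connected orientable M\"obius manifold with an orientation-reversing diffeomorphism. It contains a neighborhood of each $K_i$.

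Given $G$, choose $i$ with $\|G-G_{a_i}\|_{C^1(S)}<2\eta$. Give $S$ the structure pulled back by $\chi G+(1-\chi)G_{a_i}$. Near $\partial D$ this is the structure pulled back by $j_i$, which is also the structure of $N$ near $\partial K_i$. We can thus glue $S$ to $N\setminus K_i^\circ$ along $\partial D=\partial K_i$. The gluing uses the parametrization of the embedded ball $K_i$, so the result is $D'\#N$. The symmetry of $N$ makes the choice of orientations immaterial.
\end{proof}

\section{Retreat lemma}

Let $\Sigma=\Sp^{n-1}$, and let $s_\tau:\Sigma\to\Sp^n$, $\tau\in[0,1]$, be a smooth family of co-oriented immersions with unit normals $\mathbf n_\tau$. Put
\[
e_\tau(x,u)=\exp_{s_\tau(x)}\big(u\,\mathbf n_\tau(x)\big).
\]
There is $u_0>0$ such that each $e_\tau$ is an immersion on $\Sigma\times[-u_0,u_0]$.

Consider a M\"obius structure on $(\Sigma\times I)\#kN$, with $I$ a compact interval. We say that it \emph{runs from $(\tau,u)$ to $(\tau',u')$} if it is pulled back by $e_\tau$ near the initial boundary and by $e_{\tau'}$ near the final one. Here the two collars are identified, by increasing maps, with $\Sigma\times[u,u+\sigma)$ and $\Sigma\times(u'-\sigma,u']$ for some $\sigma>0$. Such structures can be concatenated. An immersed cylinder can only move the sphere forwards. Copies of $N$ allow it to move backwards.

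\begin{lemma}\label{lem:retreat}
For all sufficiently small $\varepsilon>0$ and all $\tau\in[0,1]$, there is a M\"obius structure on some $(\Sigma\times I)\#kN$ running from $(\tau,0)$ to $(\tau,-\varepsilon/2)$.
\end{lemma}
\begin{proof}
Give $\Sigma$ the metric induced by $s_\tau$. These metrics form a compact family, so all estimates below are uniform in $\tau$. Choose a maximal $\varepsilon$-separated set $\{x_l\}\subset\Sigma$. For small $\varepsilon$, comparison of volumes shows that a ball of radius $10\varepsilon$ contains at most $c$ of its points. We can therefore color the points with colors $1,\dots,c$ so that points of the same color are at least $10\varepsilon$ apart. Set
\[
\psi_i(x)=\sum_{x_l\text{ of color }i}\varphi\big(d(x,x_l)/\varepsilon\big).
\]
Then $0\leq\psi_i\leq1$, and $\sum_i\psi_i\geq1$ by maximality.

On $\Sigma\times[0,c]$, define
\begin{equation}\label{eq:height}
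h(x,t)=t-(c+1)\sum_{i=1}^c\theta(t-i+1)\,\psi_i(x).
\end{equation}
We have $h=t$ near $t=0$. Near $t=c$ we have $\partial_th=1$, and $h(x,c)\leq-1$. Extend $h$ over $c\leq t\leq c+1$ with $\partial_th>0$, so that $h=t-c-\frac32$ near $t=c+1$. Then $|h|$ is bounded in terms of $n$, and for small $\varepsilon$ we can define
\[
F:\Sigma\times[0,c+1]\to\Sp^n,\qquad F(x,t)=e_\tau\big(x,\varepsilon h(x,t)\big).
\]
This map has the required form near both ends. It is an immersion wherever $\partial_th>0$.

For a point $x_l$ of color $i$, choose an orthonormal frame at $x_l$ and consider the chart
\[
\kappa_l:U\to\Sigma\times[0,c],\qquad \kappa_l(y,t)=\big(\exp_{x_l}(\varepsilon y),\ t+i-1\big).
\]
These charts have disjoint images, and $\partial_th>0$ outside the union of the sets $\kappa_l(R)$. By \eqref{eq:height},
\[
h\circ\kappa_l(y,t)=t+a(y)-(c+1)\theta(t)\varphi(|y|),\qquad
a(y)=i-1-(c+1)\sum_{i'<i}\psi_{i'}\big(\exp_{x_l}(\varepsilon y)\big).
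\]
At most $c$ points of the net contribute to $a$. The rescaled metric in the coordinates $y$ converges smoothly to the Euclidean one as $\varepsilon\to0$. Hence $a$ satisfies \eqref{eq:bound} for small $\varepsilon$.

Take the stereographic chart of $\Sp^n$ centered at $s_\tau(x_l)$ whose differential there carries the image of the chosen frame, followed by $\mathbf n_\tau(x_l)$, to the standard basis. Dilate it by $1/\varepsilon$. This is a M\"obius chart. In it, the map
\[
(y,w)\mapsto e_\tau\big(\exp_{x_l}(\varepsilon y),\varepsilon w\big)
\]
converges to the identity in $C^1$ on bounded sets, uniformly in $l$ and $\tau$. So, for small $\varepsilon$, the expression of $F\circ\kappa_l$ in this chart is within $\eta$ of the model $G_a$ of \eqref{eq:model}.

Use $F$ to define the structure outside the balls $\kappa_l(D')$, and apply Proposition~\ref{prop:N} to each of them. This adds one copy of $N$ for each point of the net.
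\end{proof}

\begin{proposition}\label{prop:homotopy}
For some $k$, there is a M\"obius structure on $(\Sigma\times I)\#kN$ running from $(0,0)$ to $(1,0)$.
\end{proposition}
\begin{proof}
Fix $\varepsilon$ as in Lemma~\ref{lem:retreat}. Let $\beta:[-\varepsilon/2,0]\to[0,1]$ be smooth, equal to $0$ near the left endpoint and $1$ near the right. If $|\tau'-\tau|$ is small enough, uniformly in $\tau$, then
\[
(x,u)\mapsto e_{\tau+\beta(u)(\tau'-\tau)}(x,u)
\]
is $C^1$-close to $e_\tau$ and so is an immersion. It gives a structure running from $(\tau,-\varepsilon/2)$ to $(\tau',0)$. Subdivide $[0,1]$ finely, and alternate these structures with those of Lemma~\ref{lem:retreat}.
\end{proof}

\section{Proof of the theorem}

We use the Gromov--Phillips theorem \cite{Gromov,Phillips}, in the relative form found in \cite[\S7.2]{EM}. Let $E$ be a manifold with a foliation of codimension $n$ and normal bundle $\mathcal V$. Let $V$ be an $n$-manifold without boundary, and let $B\subset V$ be a domain such that no component of $V\setminus B$ is relatively compact. A \emph{formal solution} is a bundle map $TV\to\mathcal V$ which is an isomorphism on each fiber. A map $V\to E$ transverse to the foliation induces one through its differential. The theorem asserts the following.
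\begin{enumerate}
\item[(H1)] A formal solution which is induced by a transverse map near $B$ is homotopic, relative to a neighborhood of $B$, to one induced by a transverse map on all of $V$.
\item[(H2)] For $B=\varnothing$, two transverse maps which are homotopic as formal solutions are homotopic through transverse maps.
\end{enumerate}

\begin{proposition}\label{prop:main}
Let $M$ be closed and connected, with a formal M\"obius structure which is integrable near a domain $B\neq M$. Then, for all large $k$, the manifold $M\#kN$ has a M\"obius structure which agrees with the given one near $B$. The sums are taken away from $B$.
\end{proposition}
\begin{proof}
Let $(f,\Phi)$ be the formal structure. Choose an open coordinate ball in each of the finitely many components of $M\setminus B$, and let $V$ be $M$ minus their centers. By (H1), there is a transverse map $f_0:V\to E_\rho$ which equals $f$ near $B$ and is formally homotopic to $(f,\Phi)$. It gives a M\"obius structure on $V$.

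Let $\Delta$ be one of the balls and $\Delta^\times$ the punctured ball. Since $n\geq3$, the latter is simply connected. The homotopy over $\Delta^\times$ therefore lifts to $\widetilde M\times\Sp^n$, and we project it to $\Sp^n$. At one end we obtain an immersion $g_0:\Delta^\times\to\Sp^n$ which induces the structure of $V$. At the other end we obtain a formal immersion which extends over $\Delta$.

Because $\Delta$ is contractible, a formal immersion of $\Delta$ is homotopic to the differential of an embedding $g_1:\Delta\to\Sp^n$. Apply (H2) to $\Sp^n$ foliated by points. It shows that $g_0$ and $g_1|_{\Delta^\times}$ are joined by a family of immersions $g_\tau$, which we may take to be smooth in $\tau$ near a concentric sphere $\Sigma\subset\Delta^\times$. Let $s_\tau=g_\tau|_\Sigma$, co-oriented by the inward direction of $\Sigma$.

The maps $g_0$ and $e_0$ are local diffeomorphisms which agree on $\Sigma$ and induce the same co-orientation. So $g_0=e_0$ in a suitable collar of $\Sigma$. Likewise $g_1=e_1$ in another collar. Cut $M$ along $\Sigma$. Keep the structure of $V$ outside, use the structure pulled back by $g_1$ on the inner ball, and insert the manifold of Proposition~\ref{prop:homotopy} between them. The three structures fit together. By uniqueness of collars, the effect on $M$ is a connected sum with copies of $N$.

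Doing this in each ball gives a structure on $M\#k_0N$ for some $k_0$. Since $N$ is itself a M\"obius manifold, further copies can be added away from $B$ by \cite{Kulkarni}.
\end{proof}

Part (a) of the theorem is Lemma~\ref{lem:formal} together with Proposition~\ref{prop:main}, taking $B=\varnothing$. Part (b) is Proposition~\ref{prop:double} together with Proposition~\ref{prop:main}. In (b) the conformal classes agree near $B$, so we can choose the conformal factor to make the metrics agree there. This proves the theorem.

\begin{proof}[Proof of the corollary]
(1) If $M\#M'$ is conformally flat, then so is its open subset diffeomorphic to $M\setminus\{\mathrm{pt}\}$. Conversely, suppose that $M\setminus\{\mathrm{pt}\}$ is conformally flat, and let $C$ be the complement of an open ball about the point. Then $\two(C)=M\#\overline M$, so $M\#\overline M\#kN$ is conformally flat by (b).

A parallelizable connected open $n$-manifold immerses in $\Sp^n$ by (H1). If $M$ is simply connected, then the developing map of a structure on $M\setminus\{\mathrm{pt}\}$ is an immersion in $\Sp^n$. That open manifold is then stably parallelizable, hence parallelizable.

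(2) and (3). Sufficiency in (2) follows from (a). For necessity in both, suppose that $M\#kN$ is conformally flat. Let $\rho$ be the holonomy of the structure on $M$ minus a ball, whose fundamental group is $\pi_1(M)$. By Lemma~\ref{lem:formal}, the reduced class of $TM-\xi_\rho$ vanishes off the ball. It is thus pulled back from some $\alpha\in\widetilde{KO}(\Sp^n)$, and it suffices to show that $\alpha=0$.

If $n\equiv3,5,6,7\pmod8$, the group is zero. Suppose that $4\mid n$ and $M$ is orientable. Flat bundles have vanishing rational Pontryagin classes. So the Pontryagin numbers of $M\#kN$ and of $N$ vanish by Lemma~\ref{lem:formal}, and hence so do those of $M$. The Pontryagin character of $\alpha$ is then zero, which forces $\alpha=0$.

Finally, suppose that $M$ is simply connected and $n\equiv1,2\pmod8$. Then $\rho$ is trivial, and $\alpha$ is the obstruction to stably framing an almost parallelizable manifold. It lies in the kernel of the $J$-homomorphism \cite[\S3]{KM}, which is injective in these degrees \cite{Adams}.

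(4) is proved in the appendix.
\end{proof}

\appendix
\section{Remark on the cases $n=3,4$}

Let $M$ be a closed $3$-manifold, and let $\mathcal L$ be its orientation line bundle. Stable vector bundles over a $3$-complex are determined by $w_1$ and $w_2$, and Wu's formula gives $w_2(M)=w_1(M)^2$. Hence $TM$ is stably isomorphic to $\mathcal L^{\oplus3}$. This is stably $\xi_\rho$ for a representation into $\{\pm1\}\subset\mathrm O(3)\subset\Mob_3$. So every closed $3$-manifold is formally conformally flat, and (a) gives part (4) of the corollary.

A closed spin $4$-manifold $M$ is parallelizable away from a point. Thus $M\#\overline M\#kN$ is conformally flat for large $k$, which recovers the theorem of \cite{Kapovich}. If the signature of $M$ vanishes, then $M$ is stably parallelizable and $M\#kN$ is already conformally flat. If it does not vanish, then no $M\#kN$ is conformally flat, so the second sheet of the double cannot simply be omitted.

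\end{document}
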